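\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cy}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\iv}{^{-1}}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathsf P}
\newcommand{\MM}{\mathsf M}
\newcommand{\dist}{\operatorname{dist}}

\title{Economical Embeddings into\\ Finitely Presented Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a finitely generated group $G$ with solvable word problem lies in a finitely presented simple group $H$ whose proper subgroups are all virtually cyclic or conjugate into $G$. The conjugacy problem and the subgroup membership problem have the same Turing degrees in $H$ as in $G$. In particular, there is a Higman embedding that preserves solvability of the membership problem.
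\end{abstract}

\tableofcontents

\section{Introduction}

Higman's theorem \cite{Hi} identifies the finitely generated subgroups of finitely presented groups as the recursively presented ones. It raises the question of how closely the finitely presented overgroup $H$ can resemble the given group $G$. Clapham \cite{Cla} showed that $H$ can have solvable word problem if $G$ does. Ol'shanskii and Sapir \cite{OS}, answering a question of Collins, preserved the Turing degree of the conjugacy problem. Their embedding is \emph{Frattini}: elements of $G$ that are conjugate in $H$ are conjugate in $G$. Boone and Higman \cite{BoH} asked whether $H$ can be simple when $G$ has solvable word problem, and this was recently proved in \cite{OA1}.

These constructions give little control over the subgroups of $H$. This matters for the \emph{membership problem}: given words $u_1,\dots,u_k,w$, decide whether $w\in\la u_1,\dots,u_k\ra$. The usual embeddings rely on commuting free subgroups, and a group containing $F_2\times F_2$ has unsolvable membership problem \cite{Mi}. The simple groups of \cite{OA1} contain Thompson's group $V$, and hence $F_2\times F_2$, whatever $G$ is.

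Much more is possible with infinitely many relations. Ol'shanskii \cite{Ol1} constructed an infinite simple group whose proper subgroups are cyclic. Obraztsov \cite{Ob} (see also \cite{Ol2}) obtained ``economical'' embeddings of countable groups $G$ without involutions into simple groups whose proper subgroups are cyclic or conjugate into $G$. We prove that an economical embedding can have a finitely presented target.

\begin{theo}\label{main}
A finitely generated group $G$ has solvable word problem if and only if it embeds into a finitely presented simple group $H$ in which every proper subgroup is virtually cyclic or conjugate into $G$.
\end{theo}

For infinite $G$ the proof gives more. The subgroup $G$ is maximal and malnormal, and every proper subgroup not conjugate into $G$ is finite, infinite cyclic or infinite dihedral.

\begin{theo}\label{alg}
In Theorem \ref{main} one can choose $H$ so that $G$ is Frattini embedded, and so that the conjugacy problem and the membership problem of $H$ are Turing equivalent to the corresponding problems of $G$.
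\end{theo}

Two consequences are immediate.

\begin{cy}
A finitely generated group has solvable membership problem if and only if it embeds into a finitely presented group with solvable membership problem. The latter group can be chosen simple.
\end{cy}

\begin{cy}
Let $G$ be finitely generated with solvable word problem. If $G$ is Noetherian, or coherent, or has no free subgroups of rank $2$, then $G$ embeds into a finitely presented simple group with the same property.
\end{cy}

Theorem \ref{main} contains the Boone--Higman conjecture, and its proof is independent of \cite{OA1}. The ``if'' part is Kuznetsov's observation \cite{Ku} that finitely presented simple groups have solvable word problem.

Here is the idea of the construction. A natural plan is to put a machine into a group containing $G$ and then run through all finite subsets $A$ of that group. Unless $\la A\ra$ is already small, we add small cancellation relators forcing $A$ to generate everything, as in \cite{Ol3,Os,Hu}. The machine should derive all these relators from finitely many. There are two obstacles.

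First, the machine must not create subgroups of its own, such as $\mathbb Z^2$, on which small cancellation has no hold. So in place of the $S$-machines of \cite{OS} we use a hierarchy of tile sets, each simulating the next. The idea of such a hierarchy comes from the fixed-point tile sets of Durand, Romashchenko and Shen \cite{DRS}. Our way of subdividing tiles is designed for diagrams over groups, where tiles can be reflected and folded. Its main property is that in a reduced diagram the number of cells of level $j$ decays exponentially with $j$, up to a boundary term (Section \ref{diagrams}).

Second, the plan is circular. As soon as the relations of the machine hold, so do all the relators it will ever print. Thus there is no ``group of stage $n$'' in which to choose the next relator. We let the program of the machine read its own text. (A fixed-point argument is also used, in a different way, in \cite{OA1}.) The program adopts a relator only after it has found a finite \emph{certificate}, which verifies a linear isoperimetric inequality for small diagrams. Because high levels are sparse, the certificate implies such an inequality for large diagrams as well, in the spirit of Gromov's local-to-global principle \cite{Gr} (Section \ref{program}).

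Now suppose that the program searched forever at some point. Then it would print nothing more, and $H$ itself would be the missing group of stage $n$. The last certificate would give an action of $H$ on a hyperbolic graph. Small cancellation in that graph would produce the very certificate that the program is looking for (Section \ref{tasks}). So every search ends, and the theorems follow (Section \ref{end}).

\section{List of relations}

\subsection{Words}

A finite group $G$ can be replaced by the virtually cyclic group $G\times\mathbb Z$, in which it is Frattini embedded. So from now on $G$ is infinite, has solvable word problem, and is generated by a finite set $S$. Let $a$ be a new letter and put $Y=S\cup\{a\}$.

We shall define disjoint finite alphabets $X_1,X_2,\dots$ with union $X$. Elements of
$$\Phi=G*F(\{a\}\cup X)$$
are written as \emph{words} $w=g_0x_1g_1\dots x_ng_n$ with \emph{letters} $x_i\in(\{a\}\cup X)^{\pm1}$ and \emph{coefficients} $g_i\in G$. The \emph{length} $|w|$ is $n$. For a word over $Y$, the total number of symbols from $Y^{\pm1}$ is called its \emph{size}.

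\subsection{Tile systems and their subdivisions}

Fix a finite alphabet $\Sigma$ and a finite set $I$ of \emph{addresses}. A \emph{system} consists of finitely many \emph{edge types} and \emph{tile types}, each with a set of addresses contained in $I$. If $\theta$ is an edge type with address set $I_\theta$, then the pairs $(\theta,\alpha)$ with $\alpha\colon I_\theta\to\Sigma$ are \emph{letters} of the system. A tile type $\varphi$ with address set $I_\varphi$ comes with
\begin{itemize}
\item a set of \emph{constraints}, each a condition on the values of a function $I_\varphi\to\Sigma$ at one or two addresses;
\item for $i=1,\dots,4$, an edge type $\theta_i$ with $I_{\theta_i}\subseteq I_\varphi$, a map $p_i\colon\Sigma\to\Sigma$, a sign $\varepsilon_i$, and a symbol $y_i\in Y^{\pm1}\cup\{1\}$.
\end{itemize}
A \emph{tile} is a pair $(\varphi,\alpha)$, where $\alpha\colon I_\varphi\to\Sigma$ satisfies the constraints. We regard it as the relator
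$$x_1^{\varepsilon_1}y_1\,x_2^{\varepsilon_2}y_2\,x_3^{\varepsilon_3}y_3\,x_4^{\varepsilon_4}y_4,\qquad x_i=(\theta_i,\ p_i\circ\alpha|_{I_{\theta_i}}).$$
The list of the $\varepsilon_i$ and $y_i$ is its \emph{shape}.

Put $m=10^5$ and $Q=m^2$. Take a cylinder made of $Q+2$ circular rows of $4Q$ unit squares, numbered $0,\dots,Q+1$ from the top. Divide the top circle into four \emph{sides} of length $Q$. Cut each of the rows $0$ and $Q+1$ into $4m$ \emph{segments} of $m$ squares, with $m$ segments under each side. Fold the bottom circle onto an interval at two opposite ends of segments. The result is a disc $\DD$. Its squares are grouped into colored \emph{bricks} as follows.
\begin{itemize}
\item The bricks of row $0$ are its segments. When $\DD$ is used for a tile type, the segments under the $i$-th side are colored $1,2,1,2,\dots$ in the direction of the letter $x_i$.
\item The bricks of rows $1,\dots,Q$ are dominoes laid as in a brick wall: the joints of a row meet the midpoints of the dominoes in the adjacent rows. Their colors alternate between $3,4$ in odd rows and between $1,2$ in even rows.
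\item Row $Q+1$ is a single brick of color $3$.
\end{itemize}
Adjacent rows have no color in common.

Given a system and a coloring $I\to\{1,2,3,4\}$, we define a new system, its \emph{subdivision}. The rule is that a brick forgets the addresses of its own color.
\begin{itemize}
\item For each $\varphi$ and each square $q$ of $\DD$ there is a tile type $(\varphi,q)$. Its addresses are those of $I_\varphi$ whose color differs from that of $q$. It keeps the constraints of $\varphi$ that involve only these addresses.
\item For each $\varphi$ and each inner edge of $\DD$ there is an edge type. Its addresses are those common to the two adjacent squares.
\item For each $\theta$ and $1\le t\le Q$ there is an edge type $(\theta,t)$. Its address set is $I_\theta$ without color $1$ if $\lceil t/m\rceil$ is odd, and without color $2$ otherwise.
\end{itemize}
The edges of the $i$-th side of $\DD$ get the types $(\theta_i,1),\dots,(\theta_i,Q)$ in the direction of $x_i$. A square reads such an edge by the map $p_i$, and it reads an inner edge by the identity map. The symbol $y_i$ is placed at the corner of the last square under the $i$-th side, where that side ends. All other corner symbols are $1$.

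For a letter $x=(\theta,\alpha)$, let $\sigma(x)$ be the product of the letters of types $(\theta,1),\dots,(\theta,Q)$ obtained by restricting $\alpha$. Let $\sigma$ fix $Y$. For a tile $T=(\varphi,\alpha)$, the restrictions of $\alpha$ turn $\DD$ into a van Kampen diagram with boundary label $\sigma(T)$. We call it the \emph{standard tiling} of $T$.

\subsection{The hierarchy}

Let $w=y_1\dots y_\ell$ be a word over $Y$ of size $\ell\ge1$. Its \emph{sectors} are the relators
$$u_i\iv y_i\,u_{i+1}v_{i+1}v_i\iv,\qquad i\in\mathbb Z/\ell,$$
in new letters $u_i,v_i$. They have the form of tiles. Gluing $\ell$ consecutive sectors along the letters $u_i$, we get a diagram whose label is freely conjugate to $w$.

\begin{lemma}\label{hier}
Given a program $\PP$ that prints words over $Y$, one can compute a number $k_0$ and, for each $j\ge1$, a finite alphabet $X_j$ and a finite set of tiles $\TT_j$ with the following properties.
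\begin{enumerate}
\item $X_{j+1}$ and $\TT_{j+1}$ are the letters and the tiles of a system.
\item $\TT_j$ consists of the tiles of a subdivision of that system, together with the sectors of at most one word. The set $X_j$ contains the letters of the subdivision and of these sectors.
\item If $\PP$ finishes printing a word at step $k\ge k_0$, then its sectors lie in some $\TT_j$ with $j>k-k_0$. There are no other sectors.
\end{enumerate}
\end{lemma}

\begin{proof}
For a deterministic Turing machine $\MM$ and large $k$, define a system $\mathcal C_k$ as follows. Its addresses are the entries of a $2^k\times2^k$ table, so $I=\{0,1\}^{2k}$. There is one tile type for each shape. Its constraints say that the table is an accepting computation of $\MM$ on an input consisting of the texts of $\MM$ and $\PP$, the number $k+1$, the shape, and five arbitrary binary strings of length $l$ on parallel tracks. The number $l$ is fixed below. We store three consecutive tape squares at each address, so that every constraint involves at most two addresses. There is one edge type. Its addresses are the first $l$ entries of the input row, and $p_i$ reads the $i$-th string.

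Subdivide $\mathcal C_k$ successively with respect to all the $O(k^3)$ colorings that depend on at most three of the $2k$ coordinates. Add the sectors of the word, if any, that $\PP$ finishes printing at step $k$. Call the result $\mathcal B_k$.

Any four distinct binary strings are separated by three coordinates, so one of our colorings gives them four different colors. Each subdivision removes a color from every address set. Hence each type of $\mathcal B_k$ has at most three addresses. For the same reason, at most three prefixes of a given length survive the colorings that depend only on that prefix. So the addresses of a type can be found bit by bit in polynomial time. The type itself is given by $O(k^3)$ choices of squares and edges of $\DD$.

Thus the letters and tiles of $\mathcal B_k$ have binary codes of length polynomial in $k+|\MM|+|\PP|$. Let $l$ be the padded length of the codes for $\mathcal B_{k+1}$. There is a machine $\MM_0$ that takes $\MM,\PP,k$, a shape and five strings, and checks in polynomial time that the fifth string codes a tile of $\mathcal B_k$ with that shape whose letters are coded by the first four. It consults the instructions of $\MM$ and runs $\PP$ for $k$ steps, but it does not run $\MM$.

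Now take $\MM=\MM_0$. For all $k$ from some computable $k_0$ on, $2^k$ exceeds the running time of $\MM$ on the inputs used in $\mathcal C_k$. Then the tiles of $\mathcal C_k$ are exactly those of $\mathcal B_{k+1}$. The required sequence starts with $\mathcal B_{k_0}$, runs back through the subdivisions to $\mathcal C_{k_0}$, whose tiles are those of $\mathcal B_{k_0+1}$, and continues in the same way.
\end{proof}

\subsection{The presentation of $H$}

The tiles of $\TT_j$ other than sectors are called \emph{squares}. The words $x\iv\sigma(x)$ with $x\in X_{j+1}$ are called \emph{$\sigma$-relators}. All these relators, including the sectors in $\TT_j$, have \emph{level} $j$ and \emph{weight} $2^j$. The letters of $X_j$ also have level $j$.

Let $r_1,r_2,\dots$ enumerate the nonempty words over $S$ that are trivial in $G$. The program $\PP$, defined in Section \ref{program}, works in \emph{stages}. At stage $n$ it adopts a word $W_n$ over $Y\cup X_1$ with $|W_n|\ge1$. This word has level $0$ and a positive integer weight $\omega_n$. The program then prints $r_n$, and it prints $W_n$ if this is a word over $Y$. It does so late enough for the sectors of $W_n$ to have weight greater than $\omega_n$. For now, the number of stages may be finite.

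Let $\RR$ consist of all tiles, all $\sigma$-relators and all $W_n$, and put
$$H=\Phi/\la\!\la\RR\ra\!\ra.$$
Let $\RR_n\subseteq\RR$ consist of all squares, all $\sigma$-relators, the words $W_1,\dots,W_n$, and the sectors of the words printed at the first $n$ stages.

\begin{lemma}\label{fp}
Suppose that the first $|X_1|$ words $W_n$ have the form $xV_x$, one for each $x\in X_1$, with $V_x$ a word over $Y$. Then $Y$ generates $H$. If, moreover, there are infinitely many stages and all later $W_n$ are words over $Y$, then $H$ is finitely presented.
\end{lemma}

\begin{proof}
The first claim follows from the $\sigma$-relators. Let $H_0$ have generators $Y\cup X_1$ and relators $\TT_1$ and $xV_x$, $x\in X_1$. Interpret $x\in X_j$ in $H_0$ as $\sigma^{j-1}(x)$. By induction on $j$, the standard tilings show that all tiles hold in $H_0$. Hence so do all printed words, which include all relations of $G$ and all the remaining $W_n$. So the natural map $H_0\to H$ has an inverse.
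\end{proof}

\section{Reduced diagrams}\label{diagrams}

\subsection{Pictures and diagrams}

We use pictures, the duals of van Kampen diagrams (see \cite{BP}). Attach to a $K(G,1)$ a loop for each letter and a $2$-cell for each relator. A map in general position from a compact planar surface to this complex is a \emph{picture}. It has disjoint discs, called \emph{cells}, and disjoint \emph{arcs} labelled by letters. An arc is closed or has its ends on cells or on the boundary. The corners of a cell carry coefficients, and the boundary of a cell reads a relator or its inverse. A path that avoids the cells and crosses $k$ arcs reads a word of length $k$.

A \emph{diagram} $\Delta$ is a finite plane graph whose vertices are cells and whose edges are arcs. Some half-edges of the cells may be left unjoined, and these are called \emph{free}. A \emph{closed region} is a boundary circle of a regular neighborhood of $\Delta$ that passes no free half-edge. It is \emph{singular} if the product of its corner coefficients is not $1$ in $G$. We write
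\begin{itemize}
\item $|\Delta|$ for the number of cells;
\item $|\partial\Delta|$ for the number of free half-edges plus the number of singular regions;
\item $\beta(\Delta)$ for the number of free half-edges with labels in $X$.
\end{itemize}
The cells of a picture and the arcs joining them form a diagram. Deleting cells and cutting arcs creates no new singular regions.

A subtree of a diagram has a disc neighborhood, and hence a boundary word. A diagram or picture is \emph{reduced} if no subtree has a boundary word that bounds a disc picture of smaller total weight. This property passes to subdiagrams. Any picture can be made reduced by finitely many replacements inside discs. They change neither the boundary labels nor the elements of $H$ read along paths between boundary points.

A reduced diagram contains none of the following.
\begin{itemize}
\item[(R1)] Two mirror copies of a cell joined along corresponding half-edges.
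\item[(R2)] A chain of $\ell$ consecutive sectors of a word of size $\ell$, joined along the letters $u_i$.
\item[(R3)] A tree of at least $3Q(Q-2)$ squares forming part of one standard tiling.
\end{itemize}
Indeed, the chain in (R2) can be replaced by one $W_n$-cell or by no cells. The tree in (R3), say of level $j$ in the tiling of $T$, can be replaced by the other squares of that tiling, four $\sigma$-cells and the cell $T$. Their weight is at most $(Q^2+14Q+6)2^j<3Q(Q-2)2^j$.

\subsection{Cells of one level}

\begin{lemma}\label{one}
Let $\Delta$ be a reduced diagram whose sectors belong to words of size at most $\ell$, and put $K=2100Q+\ell$. For $j\ge1$, let $e$ be the number of half-edges with labels in $X_j$ that belong to cells of level $j$ and are not joined to cells of level $j$. Then $\Delta$ has at most $Ke$ cells of level $j$, and at most $e/2$ of them are $\sigma$-cells.
\end{lemma}

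\begin{proof}
Follow the arcs $u_i$ forward from a sector. By (R1) and (R2) we reach one of the $e$ half-edges in fewer than $\ell$ steps. So there are at most $\ell e$ sectors.

Let $s$ be the number of $\sigma$-cells of level $j$. Replace each square of level $j$ by a Euclidean square, ignoring its corner symbols $y_i$. Replace each $\sigma$-cell of level $j$ by a polygon with $Q+1$ sides, with angle $\pi$ at the $Q-1$ corners inside $\sigma(x)$ and angle $0$ at the other two. Glue these polygons according to the arcs with labels in $X_j$. We get a surface with planar components and at most $e+s$ boundary edges.

The type of a square records its position in $\DD$. Two squares glued along an inner edge of $\DD$ either have the same position, or have the two positions adjacent to that edge. In the second case the gluing is \emph{proper}. An edge inside a brick has all the addresses of the brick, so by (R1) every gluing along it is proper.

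\medskip\noindent{\bf 1. Curvature.}
The curvature of a vertex is $2\pi$ minus its total angle, or $\pi$ minus its total angle for a boundary vertex. Call a vertex \emph{defective} if it is on the boundary or has nonzero curvature. Let $D$ be the number of corners of nonzero angle at defective vertices. Let $p$ be the number of inner vertices of positive curvature.

All polygons are flat, so by the Gauss--Bonnet formula the total curvature of the vertices is at least $-2\pi(e+s)$. The positive curvatures sum to at most $2\pi p+\pi(e+s)$. Hence the negative ones sum to at least $-2\pi p-3\pi(e+s)$. All angles are multiples of $\pi/2$. So there are at most $5p+7(e+s)$ defective vertices, with total angle at most $12\pi p+17\pi(e+s)$. Therefore
\begin{equation}\label{e1}
D\le34(p+e+s).
\end{equation}

\noindent{\bf 2. Positive vertices and $\sigma$-cells.}
A \emph{run} is a maximal chain of squares glued along vertical edges inside a segment. Let $f$ be the number of runs with $m$ squares. Every other run has an unglued edge, so there are at most $e+f$ runs. Call a corner of a square \emph{special} if its position is an end of a segment on the top or bottom circle. There are at most $2(e+f)$ special corners.

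An inner vertex with no special corner has total angle at least $2\pi$. There are three cases.
\begin{itemize}
\item Suppose that its position is on neither circle. Horizontal and vertical edges alternate around it, so its degree is even. A horizontal and a vertical inner edge of a square together have all the addresses of that square. So degree $2$ would contradict (R1).
\item Suppose that it lies on the folded bottom circle. Then all gluings around it are proper, and its degree is divisible by $4$.
\item Suppose that it lies between edges of types $(\theta,t)$ and $(\theta,t+1)$. These two types alternate around it. Consecutive edges of these types are separated by a corner of a $\sigma$-cell or by two squares of one brick, that is, by an angle $\pi$.
\end{itemize}

Next, a $\sigma$-cell has $m-1$ corners between edges $(\theta,t)$ and $(\theta,t+1)$ with $m\mid t$. These two edges together have all the addresses of $\theta$. By (R1), two such corners cannot make up an inner vertex by themselves. So each of them is at a defective vertex, or is the only $\sigma$-corner at a vertex that has a special corner. We obtain
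\begin{equation}\label{e2}
p\le2(e+f),\qquad (m-1)s\le D+2(e+f).
\end{equation}

\noindent{\bf 3. Flat vertices.}
We claim the following.
\begin{itemize}
\item[$(*)$] Let $v$ be a nondefective vertex of a square. Suppose that its position is inside a horizontal side of the brick of that square, at a joint of the adjacent row of dominoes. Then the four squares at $v$ are properly glued. They are restrictions of a unique function $\alpha_v$, and $(\varphi,\alpha_v)$ is a tile of level $j+1$.
\end{itemize}
Two of the four squares are properly glued inside the given brick. The other two share a vertical edge, so they lie both in the adjacent row or both in a second copy of that brick. The two dominoes at the joint have different colors. Hence the two horizontal edges at $v$ together have all the addresses of the brick, and a second copy would contradict (R1).

So three bricks of different colors meet at $v$. Any two of them share an edge, and hence agree on their common addresses. This defines $\alpha_v$ on all of $I_\varphi$. Each constraint involves at most two colors, so it is checked in one of the three bricks. This proves $(*)$.

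Let $n_i$ be the number of squares with positions in row $i$. For $i=0$ and $i=Q+1$ we do not count the end squares of segments. By $(*)$, a counted square without defective vertices is properly glued to a square in each adjacent row of dominoes. Moving along columns, we get
\begin{equation}\label{e3}
n_i\le n_{i'}+D\qquad(0\le i\le Q+1,\quad 1\le i'\le Q).
\end{equation}

Call a square in rows $2,\dots,Q-1$ \emph{good} if it belongs to a complete domino with no defective vertex, and \emph{bad} otherwise. There are at most $2D$ bad squares. For a good domino, $(*)$ applies at its two midpoints. It then applies, through the dominoes above and below, at its four corners. So a good square is properly glued on all four sides. The ends of an edge between bricks of different colors have the same $\alpha_v$, since these two bricks together have all the addresses. Hence all squares of a connected set of good squares come from one standard tiling.

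\medskip\noindent{\bf 4. Combs.}
Choose a row $i\in[2,Q-1]$ with at most $2D/(Q-2)$ bad squares. Cut this row of $\DD$ at one place, making it a path of $4Q$ positions. A \emph{spine} is a lift of this path consisting of good squares. Let $k$ be the number of spines. From a square of row $i$ outside the spines, we reach a bad square by moving along the path. Each bad square is reached from at most $4Q$ squares. So $n_i\le4Qk+10D$.

From each square of a spine, move up to row $2$ and down to row $Q-1$, stopping at any bad square. Call this \emph{tooth} broken if it meets a bad square. Different teeth are disjoint, so at most $2D$ teeth are broken. A spine with $3Q$ unbroken teeth would contradict (R3). Hence $Qk\le2D$ and $n_i\le18D$. By (\ref{e3}), all the numbers $n_0,\dots,n_{Q+1}$ are at most $19D$. In particular,
\begin{equation}\label{e4}
(m-2)f\le n_0+n_{Q+1}\le38D.
\end{equation}

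Since $m=10^5$, (\ref{e4}) and (\ref{e2}) give $f\le D/2000$ and $s\le(D+e)/40000$. Then (\ref{e1}) gives $D\le106e$, and so $s\le e/2$. The number of squares and $\sigma$-cells is at most $19D(Q+2)+2(e+f)+s\le2100Qe$.
\end{proof}

\subsection{All levels}

\begin{lemma}\label{decay}
Let $\Delta$ and $K$ be as in Lemma \ref{one}. Let $s_0$ be the number of half-edges with labels in $X_1$ on the cells of level $0$. For every $J\ge0$, the number of cells of level greater than $J$ is at most
$$2K\bigl(2^{-J}s_0+\beta(\Delta)\bigr).$$
If $\beta(\Delta)=0$, then there are no cells of level $j\ge1$ with $2^{j-1}>s_0$.
\end{lemma}

\begin{proof}
Let $e_j$ and $s_j$ be the numbers $e$ and $s$ for level $j$. Let $\beta_j$ count the free half-edges with labels in $X_j$. Then $e_j\le s_{j-1}+\beta_j$ and $s_j\le e_j/2$. Hence
$$e_j\le2^{1-j}s_0+\sum_{i\le j}2^{i-j}\beta_i.$$
Both statements follow, since level $j$ has at most $Ke_j$ cells.
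\end{proof}

\section{The program and the first properties of $H$}\label{program}

\subsection{Certificates}

By a theorem of Lipton and Tarjan \cite{LT}, there is an integer $c_0$ with the following property. For every $N$, one can remove at most $c_0v/\sqrt N$ vertices from a planar graph with $v$ vertices so that each remaining component has at most $N$ vertices.

Suppose that $n-1$ stages are over, and let $W$ be a word over $Y\cup X_1$ with $|W|\ge1$. Put $\RR'=\RR_{n-1}\cup\{W\}$. Let $d$ be the maximal length of a relator in $\RR'$. Let $K=2100Q+\ell$, where $\ell$ is the largest size among the words printed so far and those that would be printed on adopting $W$.

A \emph{certificate} for $W$ consists of positive integers $\omega,C,N,J$ and a finite list of pictures. With $C'=20CdK$, the integers must satisfy
$$N\ge(8c_0dC)^2,\qquad N\ge(n+4)C',\qquad 2^J\ge2(n+4)dC'.$$
Consider the finitely many connected diagrams $\Delta$ over $\RR'$ with at most $N$ cells, all of level at most $J$, such that
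\begin{itemize}
\item[(C1)] $|\Delta|>C|\partial\Delta|$, or
\item[(C2)] $\Delta$ has a $W$-cell and $|\partial\Delta|\le n+4$.
\end{itemize}
For each of them, the list must contain a picture over $\RR'$ showing that $\Delta$ is not reduced when $W$ has weight $\omega$. Since $G$ has solvable word problem, certificates can be checked.

\subsection{The program}

By Kleene's recursion theorem, we may let $\PP$ use its own text. So it can compute $k_0$, the alphabets $X_j$ and the tile sets $\TT_j$.

The program runs through a list of \emph{tasks} $(A,t)$. The list starts with the tasks $(Y,x)$ for $x\in X_1$. It continues with all pairs consisting of a finite set $A$ of words over $Y$ and a symbol $t\in Y$. Suppose that $n-1$ stages are over. To complete the task $(A,t)$, the program searches in parallel for one of the following.
\begin{itemize}
\item[(i)] A derivation from $\RR_{n-1}$ showing that $\la A\ra$ is finite, or is conjugate into $G$, or lies in a subgroup $\la x,y\ra$ with $x^2=y^2=1$.
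\item[(ii)] A certificate for a word $W=tV$, where $V$ is a product of words from $A^{\pm1}$.
\item[(iii)] A word $Z$ over $Y$, a derivation from $\RR_{n-1}$ of $A\subseteq\la Z\ra$, and a certificate for a positive power $W$ of $Z$.
\end{itemize}
In case (i) it passes to the next task. In cases (ii) and (iii) it first performs stage $n$. It adopts $W_n=W$ and $\omega_n=\omega$, waits $k_0+J+\omega$ steps, and prints the words of that stage. By Lemma \ref{hier}, their sectors have level greater than $J$ and weight greater than $\omega$.

This completes the definition of $H$. The rest of this section is valid whether or not all tasks are completed.

\subsection{Consequences of the certificates}

\begin{lemma}\label{iso}
If $n=0$ or stage $n$ takes place, then every reduced diagram over $\RR_n$ satisfies $|\Delta|\le C_n|\partial\Delta|$. Here $C_0=4200Q$, and $C_n=C'$ comes from the $n$-th certificate for $n\ge1$.

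Moreover, for such $n$, a reduced diagram over $\RR$ with $\beta(\Delta)=0$ and $|\partial\Delta|\le n+4$ is a diagram over $\RR_n$. For $n=0$ it is empty.
\end{lemma}

\begin{proof}
Over $\RR_0$ we have $s_0=0$, so $|\Delta|\le C_0\beta(\Delta)$ by Lemma \ref{decay}.

Let $n\ge1$ and $v=|\Delta|$. Since $s_0\le dv$ and $2^J\ge8Cd^2K$, the number of cells of level greater than $J$ is
$$v'\le \frac{v}{4Cd}+2K|\partial\Delta|.$$
Delete these cells, creating at most $dv'$ free half-edges. Then cut at most $c_0dv/\sqrt N\le v/(8C)$ arcs so that each component has at most $N$ cells. The components are reduced diagrams over $\RR'$, so none satisfies (C1). Summing over them gives
$$v\le v'+C\Bigl(|\partial\Delta|+dv'+\frac v{4C}\Bigr)\le\frac34v+5CdK|\partial\Delta|.$$
Thus $v\le C'|\partial\Delta|$.

Suppose in addition that $\beta(\Delta)=0$ and $|\partial\Delta|\le n+4$. Then $v\le N$ and $s_0\le2^{J-1}$. By Lemma \ref{decay}, all levels in $\Delta$ are at most $J$, so $\Delta$ has no sectors of stage $n$. By (C2) it has no $W_n$-cells. Hence it is a diagram over $\RR_{n-1}$. Every diagram over $\RR$ lies over some $\RR_k$, so the second statement follows by downward induction on $k$.
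\end{proof}

Call an element or a subgroup of $H$ \emph{peripheral} if it is conjugate into $G$.

\begin{lemma}\label{mal}
\begin{itemize}
\item[(a)] $G$ embeds into $H$ as a malnormal subgroup, and $a\notin G$.
\item[(b)] If $x$, $y$ and $xy$ are nontrivial and peripheral, then they lie in one conjugate of $G$. In particular, a subgroup consisting of peripheral elements is peripheral.
\item[(c)] A subgroup containing $Y$ is neither peripheral nor virtually cyclic.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a reduced picture on a sphere with at most three holes whose boundary labels lie in $G$. Suppose that it has cells. Choose a component of its diagram such that all other components lie in one of its complementary regions. A region containing neither cells nor holes is not singular. So this component has no free half-edges and at most four singular regions, contrary to Lemma \ref{iso}.

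Thus the picture has no cells, and the relation it expresses lifts to the free product $\Phi$. Injectivity, malnormality and (b) hold in $\Phi$, by its action on the Bass--Serre tree. So they hold in $H$.

It follows that the diagram of a disc picture has no singular regions. If $a=g\in G$, then a reduced picture for $ag\iv$ has no cells by Lemma \ref{iso}, which is absurd. Finally, (c) follows from (a), since $G$ is infinite.
\end{proof}

By (c), a task with $A\supseteq Y$ can only be completed by (ii). So once the initial tasks are completed, $Y$ generates $H$.

\begin{lemma}\label{ann}
Let $U,V$ be words and let $c\iv Uc=V$ in $H$. There is a reduced diagram $\Delta$ with $|\partial\Delta|\le|U|+|V|+1$, whose free half-edges carry letters of $U$ and $V$, and there is an element $z$ such that
$$c\in\la U\ra z\qquad\text{or}\qquad z\iv Uz\in G.$$
Here $z$ is a product of letters and coefficients of $U$, $V$ and the cells of $\Delta$, or their inverses, with each occurrence used at most once. If $|V|=0$, then the second alternative holds and $V$ contributes no factors.
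\end{lemma}

\begin{proof}
Take a reduced picture on an annulus with boundary labels $U,V$, in which some path between the base points represents $c$. In the union of the cells, the arcs and the boundary, let $\Theta$ be the component containing the first boundary circle. Let $\Delta$ be the diagram formed by its cells.

Suppose that $\Theta$ contains the second circle. Then its complementary regions are discs, so $\Delta$ has no singular regions. Let $z$ be read along a simple path in $\Theta$ between the base points, pushed off the cells. Two paths between the base points differ by a power of the core of the annulus, so $c\in\la U\ra z$.

Otherwise only the region containing the second circle can be singular. Its frontier is an essential curve that crosses no arcs. Let $z$ be read along a simple path in $\Theta$ leading to this curve.
\end{proof}

\section{Every task is completed}\label{tasks}

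Throughout this section we assume, for a contradiction, that $\PP$ goes through $n\ge0$ stages and then never completes the task $(A,t)$. Then $\RR=\RR_n$. So all relators have length at most some $d$, Lemma \ref{decay} holds with a single constant $K$, and $|\Delta|\le C_n|\partial\Delta|$ for all reduced diagrams.

\subsection{The coset graph}

Let $\Gamma$ have the cosets $gG$ as vertices, with an edge from $gG$ to $gxG$ for each $g\in H$ and each $x\in\{a\}\cup X$. Put $o=G$. A closed path of length $l$ bounds a reduced picture with at most $C_nl$ cells, each of bounded perimeter. So $\Gamma$ is hyperbolic \cite[III.H.2.9]{BH}.

We use the following standard facts about hyperbolic spaces (see \cite{CDP,BF}).
\begin{itemize}
\item Quasi-geodesics with close endpoints are at bounded Hausdorff distance, and a path that is quasi-geodesic on a large enough scale is quasi-geodesic.
\item If $u$ is loxodromic with translation length $\tau$, then $\dist(o,u^ko)-k\tau$ is bounded for $k\ge0$.
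\item There is a constant $\kappa$ such that, if none of $g,h,gh$ is loxodromic, then some vertex is moved at most $\kappa$ by both $g$ and $h$.
\end{itemize}

The next proof adapts the method of isolated components (see \cite{DGO}) to letters of high level.

\begin{lemma}\label{bdd}
A subgroup $L$ with a bounded orbit in $\Gamma$ is finite or peripheral.
\end{lemma}

\begin{proof}
In this proof, give the $X$-edges length $25K$ and the $a$-edges length $1$. Let $O$ be a bounded orbit. For a vertex $v$, put $\rho(v)=\max_{y\in O}\dist(y,v)$. It suffices to show that the set of vertices minimizing $\rho$ is finite. Indeed, this set is nonempty and $L$-invariant, and by malnormality only $1$ fixes two vertices.

Suppose that this bounded set is infinite. Join a fixed vertex to its points $z_i$ by geodesics. After passing to a subsequence, the geodesics coincide up to a vertex $v$ and then continue as paths $q_i$ with pairwise distinct first edges. Choose $y\in O$ with $\dist(y,v)=\rho(v)$. We show that $\dist(y,z_i)>\dist(y,v)$ for some $i$, which contradicts the choice of $z_i$. We may assume that $y\ne v$.

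Choose geodesics $p$ from $y$ to $v$ and $p_i$ from $y$ to $z_i$. The triangles $pq_ip_i\iv$ bound reduced pictures with boundedly many cells. Passing to a subsequence again, we have one of two cases.

{\bf Case 1.} The first edges of the $q_i$ have the same label. Then the coefficients at the corner between $p$ and $q_i$ are pairwise distinct. The coefficients around the region at this corner have product $1$, and the coefficients of cells come from a finite set. So for some $i$ this region meets another corner of the boundary. Then the triangle passes through $v$ a second time, necessarily along $p_i$. Hence $\dist(y,z_i)>\dist(y,v)$.

{\bf Case 2.} The levels of the first edges tend to infinity. We may assume that the pictures have the same underlying graph, and that the level of each cell and arc is constant or tends to infinity. Call those of the second kind \emph{deep}. For large $i$, every cell at an end of a deep arc is deep, and every arc at a deep cell is deep or labelled by $a$.

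In the union of the deep cells and arcs, let $\Theta$ be the component that starts at the first edge of $q_i$. Suppose that it has $k$ ends on the boundary. None of them is on $p$. By Lemma \ref{decay}, $\Theta$ has at most $2Kk$ cells, and each has at most four $a$-half-edges. Follow the frontier of $\Theta$ from $v$ until it returns to the boundary, at a vertex $v'$. This shows that $\dist(v,v')\le8Kk$.

If all the ends of $\Theta$ were on $q_i$, they would lie between $v$ and $v'$, and we would have $\dist(v,v')\ge25Kk$. So $v'$ lies on $p_i$, and all the ends are on $q_i$ or on $p_i$ after $v'$. Therefore
$$25Kk\le\dist(v,z_i)+\dist(v',z_i)\le8Kk+2\dist(v',z_i).$$
It follows that $\dist(v',z_i)>\dist(v',v)$, and again $\dist(y,z_i)>\dist(y,v)$.
\end{proof}

\begin{lemma}\label{lox}
A subgroup $L$ without loxodromic elements is finite or peripheral.
\end{lemma}

\begin{proof}
By Lemma \ref{mal}(b) we may assume that $L$ has a nonperipheral element $u$. If $u$ moves a vertex $co$ at most $\kappa$, then $c\iv uc$ is represented by a word of length at most $\kappa$. By Lemmas \ref{ann} and \ref{iso}, $co$ is then within a distance $\kappa'$ of $\la u\ra o$, where $\kappa'$ depends only on $u$.

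Every $g\in L$ moves some such vertex at most $\kappa$. So it moves some vertex $u^io$ at most $\kappa+2\kappa'$. Applied to the powers of $u$, this shows that $\la u\ra o$ is bounded. Hence $Lo$ is bounded, and Lemma \ref{bdd} applies.
\end{proof}

For a loxodromic element $u$, let $E(u)$ be the commensurator of $\la u\ra$.

\begin{lemma}\label{elem}
Let a word $U$ over $Y$ represent a loxodromic element $u$.
\begin{itemize}
\item[(a)] For every $R$ there is $k(R)$ with the following property. If $\dist(o,co)\le R$ and $\dist(u^ko,cu^{k'}o)\le R$ for some $k\ge k(R)$ and $k'\in\mathbb Z$, then $c\in E(u)$.
\item[(b)] $E(u)$ is infinite cyclic or infinite dihedral.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take a reduced picture on a rectangle with top $U^k$, bottom $U^{k'}$, and lateral sides of length at most $R$, the left one representing $c$. There is a constant $\lambda$, depending only on $U$, such that the following holds when $k$ is large compared with $R$. The picture has at most $\lambda k$ half-edges and boundary letters in total, and every curve joining the lateral sides crosses at least $k/\lambda$ arcs.

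By Menger's theorem and planar duality, the top and the bottom are joined by at least $k/\lambda$ arc-disjoint paths in the picture. At least half of them have at most $2\lambda^2$ arcs. Here $\beta\le2R$. So by Lemma \ref{decay} there is $J$, depending only on $U$, such that for large $k$ at most $k/(4\lambda)$ of the paths meet cells of level greater than $J$.

The words read along the remaining short paths come from a finite set. Each such path gives an equality $c=u^ifu^{-i'}$, where $f$ lies in a finite set $F$ depending only on $U$. Each value of $i$ comes from at most $|U|$ paths. So for large $k$ the same $f$ occurs with two different values of $i$, and then $c\in E(u)$.

(b) An element $c\in E(u)$ satisfies the hypothesis of (a) with $R=\dist(o,co)$ and arbitrarily large $k$. Hence $E(u)\subseteq\la u\ra F\la u\ra$. Each double coset in $E(u)$ is a finite union of cosets, so $E(u)$ is virtually cyclic.

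It remains to exclude a nontrivial finite normal subgroup. An element $x\ne1$ of such a subgroup commutes with a power of $u$. But the centralizer of $x$ has a bounded orbit: by malnormality if $x$ is peripheral, and by Lemmas \ref{ann} and \ref{iso} otherwise.
\end{proof}

\subsection{The next relator}

Since search (i) fails, $\la A\ra$ is infinite and not peripheral. So some product $U$ of words from $A^{\pm1}$ represents a loxodromic element $u$. If $A\subseteq E(u)$, then $E(u)$ is cyclic, again because (i) fails. In that case $A\ne Y$, so $Y$ generates $H$ and $E(u)=\la Z\ra$ for a word $Z$ over $Y$.

For a word $W$, let $\ell_W$ be the bi-infinite path in $\Gamma$ through $o$ labelled $\dots WWW\dots$. The next two lemmas are a version of small cancellation theory over hyperbolic spaces (compare \cite{Ol3,Os,Hu}).

\begin{lemma}\label{sc}
There is $\lambda$ such that, for all $\mu,R>0$, there are arbitrarily long words $W$ of the form required in (ii) or (iii) with the following properties.
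\begin{itemize}
\item[(a)] The translation length of $W$ is at least $|W|/\lambda$.
\item[(b)] Let $p$ be a subpath of $\ell_W$ of length at least $\mu|W|$. Let $q$ be a subpath of $c\ell_W$, traversed in either direction. Suppose that their initial vertices are at distance at most $R$, and so are their terminal vertices. Then $q$ runs in the positive direction and $c$ commutes with $W$.
\end{itemize}
\end{lemma}

\begin{proof}
If $A\subseteq E(u)=\la Z\ra$, take a high power of $Z$ and apply Lemma \ref{elem}(a).

Otherwise choose $s\in A\setminus E(u)$, and choose $s'\in\{t,ts\}$ outside $E(u)$. Put
$$W=s'\,U^{(k+1)h}\,s\,U^{(k+2)h}\,s\cdots s\,U^{2kh}.$$
By Lemma \ref{elem}(a), the rays $(u^{-i}o)_{i\ge0}$ and $(su^io)_{i\ge0}$ have bounded Gromov product, and the same holds for $s'$. So for large $h$ the path $\ell_W$ is quasi-geodesic, with constants independent of $k$ and $h$. This gives (a).

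Call the subpaths labelled by the displayed powers of $U$ \emph{syllables}. A syllable read from an element $g\in H$ has \emph{axis} $gE(u)$. Consecutive syllables have different axes. Choose $k\ge3$ so large that $p$ must contain six full syllables, and then let $h$ be very large. Below, ``bounded'' means independently of $h$.

The paths $p$ and $q$ are at bounded Hausdorff distance. By Lemma \ref{elem}(a), syllables with different axes can stay close only along a bounded stretch. So a syllable cannot stay close to two consecutive syllables along long stretches of both. Hence each of two consecutive middle syllables of $p$ has its endpoints at bounded distance from those of a syllable of $q$ with the same axis.

Different exponents in $W$ differ by at least $h$, so matched syllables have equal exponents. As $k\ge3$, the path $q$ therefore runs in the positive direction. Some element $cW^j$ carries our two syllables to their partners. It preserves both axes and their directions. The elements preserving an axis and its direction form an infinite cyclic group, and for different axes these groups meet trivially. So $cW^j=1$.
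\end{proof}

Put $b=n+5$ and $R_0=\lceil8\lambda dC_n\rceil$. Choose $W$ as in Lemma \ref{sc}, with $|W|\ge4\lambda b$, $\mu|W|\ge2$, and
$$R=2dR_0+2,\qquad \mu=\frac1{24\lambda(b+1)d^{R_0}}.$$

\begin{lemma}\label{green}
Let $\Delta$ be a connected diagram over $\RR\cup\{W\}$ with $w\ge1$ $W$-cells and $|\partial\Delta|\le bw$. Suppose that the diagram $\Delta_0$ obtained by deleting the $W$-cells is reduced. Then two $W$-cells and a path in $\Delta$ joining them through $\Delta_0$ form a tree whose boundary word is trivial in $H$.
\end{lemma}

\begin{proof}
Draw $\Delta$ on the sphere. Puncture each region that is singular or has a free half-edge, and run the free half-edges to the punctures. There are at most $bw$ punctures. Outside the $W$-cells and the punctures we have a picture over $\RR$.

Since $|\partial\Delta_0|\le2w|W|$, the cells of $\Delta_0$ have at most $2dC_nw|W|$ half-edges. Define the \emph{depth} of a cell as its distance in $\Delta$ from the set of $W$-cells. For some $\rho<R_0$, at most $w|W|/(4\lambda)$ arcs join depth $\rho$ to depth $\rho+1$. For each cell of depth between $1$ and $\rho$, choose an arc to a cell of smaller depth. This gives $w$ disjoint trees rooted at the $W$-cells. Let $D_1,\dots,D_w$ be their disc neighborhoods.

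A \emph{bridge} is an arc outside these trees with both ends on $\bigcup D_i$. It is \emph{trivial} if it cuts off an unpunctured disc from the complement of $\bigcup D_i$. That complement is not itself an unpunctured disc, since $W\ne1$ in $H$. So the discs cut off by trivial bridges are nested or disjoint.

Go around the union of $D_i$ and the discs cut off by its trivial bridges. This curve reads a conjugate of $W^{\pm1}$, so it crosses at least $|W|/\lambda$ arcs. Each crossing is at a free half-edge, at an arc leading to depth $\rho+1$, or at an end of a nontrivial bridge. Summing over $i$, we find at least $w|W|/(4\lambda)$ nontrivial bridges.

By Euler's formula, they fall into at most $3(b+1)w$ classes of parallel arcs. So one unpunctured rectangle contains at least $|W|/(12\lambda(b+1))$ parallel bridges. Each half-edge of a $W$-cell leads through its tree to at most $d^{R_0}$ ends of bridges.

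Extend the two outermost bridges of the rectangle through the trees to the $W$-cells. The words read along these two paths have length at most $R$. Together with two subpaths of the boundaries of $W$-cells, one of length at least $\mu|W|$, they bound a disc over $\RR$. Lemma \ref{sc}(b) now shows that the two $W$-cells have opposite orientations, so they are distinct. It also shows that the boundary word of the tree formed by these cells and one of the two paths is trivial in $H$, because this word is conjugate to a commutator of $W$ and $c$.
\end{proof}

\begin{lemma}\label{done}
The program completes every task, and there are infinitely many stages.
\end{lemma}

\begin{proof}
Under the assumption of this section, we produce a certificate for $W$ at stage $n+1$. Put $C=1+C_n(|W|+1)$ and choose $N,J$ as required.

Let $\Delta$ be a connected diagram over $\RR\cup\{W\}$ with $w$ $W$-cells. Suppose that $\Delta_0$ is reduced and that $\Delta$ has no tree as in Lemma \ref{green}. Then $w=0$ or $|\partial\Delta|>bw$. So (C2) fails. Also
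$$|\Delta|\le w+C_n(w|W|+|\partial\Delta|)\le C|\partial\Delta|,$$
so (C1) fails too.

Thus each of the finitely many diagrams to be examined has a nonreduced $\Delta_0$ or has such a tree. Fill the boundary words of these trees by pictures over $\RR$, and choose $\omega$ greater than all their weights. This is a certificate. So search (ii) or (iii) succeeds, contrary to our assumption.

Hence every task is completed. Infinitely many tasks have $A\supseteq Y$, and each of them gives a stage.
\end{proof}

\section{The end of the proof}\label{end}

By Lemmas \ref{fp} and \ref{done}, $H$ is finitely presented and generated by $Y$. The constants $C_n$ are computable. If $\la A\ra\ne H$, choose $t\in Y\setminus\la A\ra$. The task $(A,t)$ must have been completed by (i) or (iii). Therefore:
\begin{itemize}
\item[$(**)$] Every finitely generated proper subgroup of $H$ is finite, peripheral, or contained in an infinite dihedral subgroup.
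\end{itemize}

\begin{lemma}\label{fin}
Given words $U,V$ over $Y$, one can compute a finite set $Z(U,V)\subseteq H$ with the following properties. If $U$ is not peripheral, then every $c$ with $c\iv Uc=V$ lies in $\la U\ra Z(U,V)$. If $U$ is peripheral, then $z\iv Uz\in G$ for some $z\in Z(U,1)$.

In particular, a nonperipheral element generates a subgroup of finite index in its centralizer.
\end{lemma}

\begin{proof}
The diagram in Lemma \ref{ann} has $\beta=0$ and $|\partial\Delta|\le|U|+|V|+1$. By Lemmas \ref{iso} and \ref{decay}, it lies over a known $\RR_n$, and we can compute bounds for its number of cells and for their levels. This leaves finitely many possibilities for $z$. For peripheral $U$, use Lemma \ref{ann} with $V\in G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $L$ be an infinite proper subgroup that is not peripheral.

Suppose first that $L$ has a nonperipheral element $u$ of infinite order. For $g\in L$, the subgroup $\la u,g\ra$ lies in an infinite dihedral group by $(**)$, so $g\iv ug=u^{\pm1}$. By Lemma \ref{fin}, $L$ is virtually cyclic. By $(**)$, it is infinite cyclic or infinite dihedral.

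Suppose that there is no such element. By $(**)$ and malnormality, every infinite finitely generated subgroup of $L$ is then peripheral. If $P$ were one, all the subgroups $\la P,g\ra$ with $g\in L$ would lie in the same conjugate of $G$, and $L$ would be peripheral. So $L$ is locally finite.

An infinite locally finite group has an infinite abelian subgroup \cite{HK}. By Lemma \ref{fin} and malnormality, this subgroup is peripheral. So we may assume that $L\cap G$ is infinite. Choose a finite subgroup $F\le L$, not contained in $G$, such that $P=F\cap G$ has at least five elements. The $F$-conjugates of $P\setminus\{1\}$ cover $|F|(1-1/|P|)$ elements. Fix $1\ne x\in P$. At least $3|F|/5>|P|$ elements $y$ have both $y$ and $xy$ in this union. By Lemma \ref{mal}(b), all of them lie in $P$, a contradiction. This proves the statement about subgroups.

It follows from this and malnormality that $G$ is maximal. Finally, let $N$ be a nontrivial proper normal subgroup. It is not peripheral, since $G\cap aGa\iv=1$. So it is virtually cyclic, and hence it has an element $z\ne1$ with finitely many conjugates in $H$. The centralizer of $z$ meets both $G$ and $aGa\iv$ nontrivially. By malnormality, $z$ lies in both, which is impossible. Thus $H$ is simple.
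\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
A malnormal subgroup is Frattini embedded. So both problems for $G$ reduce to those for $H$, and we need the converse reductions.

Being finitely presented and simple, $H$ has solvable word problem. Membership in $G$ is decidable, because $w\notin G$ is equivalent to $\la G,w\ra=H$, which is recursively enumerable. By Lemma \ref{fin}, we can decide whether an element is peripheral and, if it is, conjugate it into $G$.

{\bf Conjugacy.} If $u$ and $v$ are both peripheral, the question reduces to one about $G$. If, say, $u$ is not peripheral, it suffices to test the conjugators in $Z(u,v)$.

{\bf Membership.} We need to recognize infinite dihedral groups. Call a pair of involutions $x,y$ \emph{rigid} if $xy$ is not peripheral and no $c\ne1$ preserves the set $\{x,y\}$ under conjugation. A finite dihedral group $\la x,y\ra$ contains such an element $c$. So a rigid pair generates an infinite dihedral group.

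Rigidity is decidable. If $x$ or $y$ is not peripheral, Lemma \ref{fin} gives finitely many candidates for $c$. Otherwise we may assume that $x\in G$ and $y\in tGt\iv$, where $t\notin G$ is given as a word over $Y$. By malnormality, a nontrivial $c$ must exchange $x$ and $y$. Then $c=tg$ and $tgtg'=1$ for some $g,g'\in G$. In a reduced picture for this relation, the corners $g$ and $g'$ lie in different regions, since $t\notin G$. So $g\iv$ is the product of the other coefficients around its region. As in Lemma \ref{fin}, this leaves a computable finite set of candidates.

Every infinite nonperipheral proper subgroup lies in a group generated by a rigid pair. Indeed, it normalizes an infinite cyclic subgroup $\la u\ra$ with $u$ nonperipheral. The normalizer of $\la u\ra$ is virtually cyclic by Lemma \ref{fin}. By $(**)$ it lies in an infinite dihedral group $\la x,y\ra$, and so equals it. An element preserving $\{x,y\}$ normalizes $\la u\ra$. So it lies in $\la x,y\ra$, and hence it is trivial.

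Thus, for any finite set $A$, a search finds one of the following: expressions for the elements of $Y$ in terms of $A$; a multiplication table of $\la A\ra$; a conjugation of $A$ into $G$; or expressions for the elements of $A$ in terms of a rigid pair. In particular, we can decide whether $\la A\ra=H$.

To decide whether $w\in\la A\ra$, apply this search to $A\cup\{w\}$. If this set generates $H$, then $w\in\la A\ra$ if and only if $\la A\ra=H$. Otherwise the question becomes one about an explicit finite group, the infinite dihedral group, or $G$.
\end{proof}

\end{document}
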